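\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title{The Boltzmann--Grad limit without stability of the interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Boltzmann equation is derived from Newton's equations for any pair potential of finite range which is smooth apart from a possible repulsive singularity at the origin. Neither thermodynamic stability nor radial symmetry is assumed, so that purely attractive wells are included. The convergence holds for a short time for large data, and for all times for a rare cloud in the vacuum, under a condition on the initial datum which involves only the range of the potential. Stability is replaced by a bound, valid with high probability, on the number of pairs that interact simultaneously in a dynamical cluster.
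\end{abstract}

\section{Introduction}

The Boltzmann equation was first derived from a mechanical model by O.~E.~Lanford \cite{La}, for hard spheres and for a short time. R.~Illner and M.~Pulvirenti \cite{IP} removed the restriction on the time for a rare cloud of spheres expanding in the vacuum. Pair potentials $\Phi$ of finite range were considered by F.~King \cite{Ki} when $\Phi\ge0$, and by I.~Gallagher, L.~Saint-Raymond and B.~Texier \cite{GST} for a class of repulsive forces. M.~Pulvirenti, C.~Saffirio and S.~Simonella \cite{PSS} extended the short time theorem to the smooth radial potentials which are \emph{stable}, that is
\begin{equation}\label{stab}
\sum_{1\le a<b\le n}\Phi(x_a-x_b)\ge-\mathrm{const}\cdot n\qquad\text{for all }n\text{ and all }x_1,\dots,x_n .
\end{equation}

In these proofs, \eqref{stab} turns the conservation of energy into a bound on the velocities. The condition fails for every purely attractive well, and more generally whenever $\Phi$ is continuous and $\Phi(0)<0$ or $\int\Phi<0$. In such cases $n$ particles can release a kinetic energy of order $n^2$. The Gibbs weights on which the usual estimates rest cannot be summed over $n$, and the gas has no thermodynamics \cite{Ru}. The Boltzmann equation, on the other hand, depends on $\Phi$ only through the two--body problem and is insensitive to all this. One would like to know whether it still describes the gas, or whether a rare local collapse can spoil the limit.

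The recent derivations for long times leave this question open. Y.~Deng, Z.~Hani and X.~Ma \cite{DHM} reached the whole lifespan of a regular solution for hard spheres. Their theorem has been extended to stable radial potentials in dimension three by OpenAI \cite{OA}, and to a class of repulsive radial potentials, with a rate and in any dimension, by Y.~Deng, N.~Jiang and Y.~Wu \cite{DJW}. To our knowledge, no derivation is available for an unstable potential on any interval of time.

We state the result informally. Take about $\e^{1-d}$ particles in $\R^d$, $d\ge2$, interacting through $\Phi(\cdot/\e)$, and distributed at time zero independently with density $f_0$, except that no two of them interact. \emph{We prove that the correlation functions converge in $L^1$ to products of the solution of the Boltzmann equation for every finite--range potential which is smooth up to a repulsive singularity at the origin, stable or not, radial or not. The convergence holds for a short time if $f_0$ is large, and for all times if $f_0$ is a rare cloud.} For large data we do not reach the whole lifespan of the solution, as \cite{OA} does in the stable case.

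The method consists in discarding a small set of initial configurations. We group the particles into dynamical clusters, and show that with high probability no cluster ever contains more than $m$ interacting pairs, where $m$ depends neither on $\e$ nor on the size of the cluster. The potential energy of a whole cluster is then bounded below by a constant, which is more than \eqref{stab} would give. To obtain this we integrate over the state of a cluster in two ways. Starting from time zero, we find that its size and its energy are at most logarithmic in $1/\e$. Starting from an instant at which many pairs interact, and using Liouville's theorem, we gain a factor $\e$ for each independent pair. The second estimate may lose any fixed power of $\e$, since $m$ is at our disposal.

The convergence is then deduced from an equation for the probability that the gas misses a given family of paths. The discarded set enters this equation only as an additive error. Recollisions are excluded by linear algebra in the collision times, with no information on the cross--section.

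Several tools come from earlier work. Dynamical clusters go back to Sinai \cite{Sin}. Their expansion for hard spheres, with the successive integration of relative positions, is due to Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}, and their kinetic description to Patterson, Simonella and Wagner \cite{PSW}. We eliminate degrees of freedom by the change of variables to the first contact, as is done for hard spheres in \cite{Si}. The use of Liouville's theorem on a grid of times to exclude multiple encounters is modelled on Alexander \cite{Al}; encounters of many particles are also truncated, for repulsive forces, in \cite{DJW}. Our equation for the avoidance probability is of Kirkwood--Salsburg type \cite{Ru}, and we solve it with weights as in Koteck\'y and Preiss \cite{KP}.

Section \ref{sec:sys} describes the particle system and its initial measure. Section \ref{sec:hist} introduces coordinates on clusters. The results are stated in Section \ref{sec:res} and proved in Section \ref{sec:proofs}, and Section \ref{sec:conc} contains the conclusions. Two facts about scattering and recollisions are proved in the Appendix.

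\section{The particle system}\label{sec:sys}

\subsection{Dynamics and notations}

Let $d\ge2$. Our only assumption on the potential is the following.

\medskip\noindent
\textbf{(H)} \emph{$\Phi$ is even and vanishes for $|y|\ge1$. Either $\Phi\in C^2(\R^d)$, or $\Phi\in C^2(\R^d\setminus\{0\})$ and $\Phi(y)\to+\infty$ as $y\to0$.}
\medskip

We put $B=-\inf\Phi\in[0,\infty)$. A configuration $Z=(z_1,\dots,z_n)$, with $z_a=(x_a,v_a)\in\R^{2d}$, evolves by
\begin{equation}
\dot x_a=v_a,\qquad \dot v_a=-\frac1\e\sum_{b\ne a}\nabla\Phi\Big(\frac{x_a-x_b}{\e}\Big).
\end{equation}
For fixed $n$, conservation of energy keeps the velocities bounded and, in the singular case, keeps the particles apart. Hence the flow is global. It preserves Lebesgue measure and commutes with translations and Galilean boosts, and the centre of mass moves freely.

Two particles form a \emph{bond} at time $t$ if $|x_a(t)-x_b(t)|\le\e$. Let $D_n$ be the set of configurations without bonds. If $Z\in D_n$ has at most $m$ bonds at each time of $[0,t)$, then
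\begin{equation}\label{energy}
\sum_a|v_a(u)|^2\le\sum_a|v_a(0)|^2+2Bm,\qquad 0\le u\le t .
\end{equation}

The relative motion of two particles, in microscopic units, is $\ddot y=-2\nabla\Phi(y)$. The incoming data $y(0)=\om$, $\dot y(0)=g$ form the set
\[
\Sigma=\{(\om,g)\in S^{d-1}\times\R^d:\ g\cdot\om<0\},\qquad\text{with measure}\quad d\sigma=|g\cdot\om|\,d\om\,dg .
\]

\begin{prop}\label{p:scat}
For almost every $(\om,g)\in\Sigma$ the orbit leaves the unit ball in finite time, in a state $(\om',g')$ with $|g'|=|g|$ and $g'\cdot\om'>0$. The map $(\om,g)\mapsto(-\om',g')$ is an involution of $\Sigma$ which preserves $\sigma$.
\end{prop}

This is classical, and we recall the proof in the Appendix. For incoming velocities $v,v_*$ with $g=v-v_*$, the outgoing ones are
\begin{equation}\label{scat}
v'=\tfrac12(v+v_*+g'),\qquad v_*'=\tfrac12(v+v_*-g').
\end{equation}
Writing $t_-=\max(-t,0)$, the Boltzmann equation reads
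\begin{equation}\label{boltz}
(\partial_t+v\cdot\nabla_x)f=Q(f,f):=\int dv_*\,d\om\,(g\cdot\om)_-\big[f(v')f(v_*')-f(v)f(v_*)\big],\qquad f(0)=f_0 .
\end{equation}
We set $\kappa=\int(e\cdot\om)_-\,d\om$, where $e$ is any unit vector.

\subsection{The initial measure}

We assume that $f_0$ is continuous and that, for some $A,\alpha>0$,
\begin{equation}\label{data}
0\le f_0(z)\le Ae^{-q(z)},\qquad q(x,v)=|v|^2+\alpha|x|^2 .
\end{equation}
The coefficient of $|v|^2$ is fixed by the unit of time. This is no restriction, because a change of that unit only multiplies $\Phi$ by a constant. We write $q(Z)=\sum_aq(z_a)$. Given a final time $T<\infty$, we put
\begin{equation}
\lambda(t)=A(1+\alpha t^2)^{-d/2},\qquad\Lambda=\int_0^T\lambda(t)\,dt .
\end{equation}

Let $\mu=\e^{1-d}$. The initial configuration $\Xi$ of the gas has a random number $N$ of particles, and its law is proportional to
\[
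\frac{\mu^N}{N!}\,f_0^{\otimes N}\,\ind_{D_N}\,dz_1\cdots dz_N .
\]
Separating a group of particles from the others gives, for $h\ge0$ symmetric in the labels,
\begin{equation}\label{insert}
\E\sum_{Z\subset\Xi}h(Z,\Xi\setminus Z)=\sum_n\frac{\mu^n}{n!}\int_{D_n}dZ\,f_0^{\otimes n}(Z)\;\E\big[h(Z,\Xi)\,\ind(\text{no initial bond joins }Z\text{ to }\Xi)\big].
\end{equation}
In particular all moments of $N/\mu$ are bounded as $\e\to0$. The rescaled correlation functions $F^\e_j(t)$ are defined by
\begin{equation}
\E\sum_{a_1,\dots,a_j\ \text{distinct}}\varphi\big(z_{a_1}(t),\dots,z_{a_j}(t)\big)=\mu^j\int F_j^\e(t)\,\varphi .
\end{equation}
Below, $C$ denotes constants depending only on $d$. The constants in $O(\cdot)$ may depend on everything except $\e$.

\section{Cluster histories}\label{sec:hist}

Join two particles if they form a bond at some time of $[0,t]$. The components of the resulting graph are the \emph{$t$--clusters}, and a configuration is \emph{$t$--connected} if it has only one. By uniqueness for Newton's equations, $Z\subset\Xi$ is a $t$--cluster if and only if, when $Z$ and $\Xi\setminus Z$ are evolved separately, $Z$ is $t$--connected and no bond joins it to $\Xi\setminus Z$ during $[0,t]$. In this section we parametrize the connected configurations.

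\subsection{Coordinates on a cluster}

We start from an elementary change of variables. Let $y_1,y_2,\dots$ be finitely many $C^1$ curves in $\R^d$, and let $X$ satisfy $\min_c|X+y_c(0)|>\e$. Let $t$ be the first time at which this minimum equals $\e$, let $c$ be the least index that realizes it, and put $\e\om=X+y_c(t)$. Where $t$ exists, $X=\e\om-y_c(t)$ is a one--to--one parametrization, $\dot y_c(t)\cdot\om\le0$, and the area formula gives
\begin{equation}\label{contact}
dX=\e^{d-1}\,(\dot y_c(t)\cdot\om)_-\,dt\,d\om .
\end{equation}

Let $Z\in D_n$ be $T$--connected. Order the pairs by the time of their first bond, resolving ties lexicographically. Starting from the partition into $n$ singletons, go through the pairs in this order and keep those which join two different blocks; each of them merges the two blocks. We obtain $n-1$ \emph{mergings}. The $k$--th is described by its pair $a_k<b_k$, its time $t_k$, and
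\[
\e\om_k=x_{a_k}(t_k)-x_{b_k}(t_k),\qquad g_k=v_{a_k}(t_k)-v_{b_k}(t_k).
\]

Accordingly, we call \emph{history} a list $\theta=(a_k,b_k,t_k,\om_k,g_k)_{k=1}^{n-1}$ in which the pairs $a_k<b_k$ are the edges of a tree on $\{1,\dots,n\}$, $0<t_1<\dots<t_{n-1}\le T$, and $(\om_k,g_k)\in\Sigma$. Histories carry the measure
\[
\int d\theta=\sum_{n\ge1}\frac1{n!}\sum_{(a_k,b_k)}\int\prod_{k=1}^{n-1}dt_k\,d\sigma(\om_k,g_k).
\]
For $n=1$ there is one history, of mass one, and $t_0=0$.

A configuration is rebuilt from a history as follows. Suppose that, after $k-1$ steps, the initial configuration of each block is known up to the addition of a common vector of $\R^{2d}$. Let $\xi_a(t)$ be the position of particle $a$ relative to the centre of mass of its block, when the block evolves alone. Let $I_k\ni a_k$ and $J_k\ni b_k$ be the two blocks to be merged. The difference $\eta_k=(X_k,V_k)$ between their mean initial states is determined by
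\begin{equation}\label{eta}
X_k+t_kV_k+\xi_{a_k}(t_k)-\xi_{b_k}(t_k)=\e\om_k,\qquad V_k+\dot\xi_{a_k}(t_k)-\dot\xi_{b_k}(t_k)=g_k .
\end{equation}
After $n-1$ steps we obtain a configuration $Z^\e(\theta)$, which we normalize by $\sum_az_a=0$. We write $Z^\e(\theta)+\bar z$ when $\bar z\in\R^{2d}$ is added to every particle. The history is \emph{admissible} if $Z^\e(\theta)$ is well defined, belongs to $D_n$, and has the mergings listed in $\theta$.

The construction also makes sense for $\e=0$. The particles then move freely, except that at time $t_k$ the particles $a_k,b_k$ meet and change their velocities according to \eqref{scat}. In this case almost every history is regarded as admissible.

The $\eta_k$ are Jacobi coordinates, with reduced masses $|I_k||J_k|/(|I_k|+|J_k|)\ge1/2$. Therefore, for $\e\ge0$,
\begin{equation}\label{jacobi}
q\big(Z^\e(\theta)+\bar z\big)=q\big(Z^\e(\theta)\big)+n\,q(\bar z),\qquad q\big(Z^\e(\theta)\big)\ge\frac12\sum_kq(\eta_k).
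\end{equation}

\begin{prop}\label{p:coord}
Almost every $T$--connected $Z\in D_n$ has distinct merging times. For $\varphi\ge0$ and $t\le T$,
\begin{equation}\label{coord}
\sum_n\frac{\mu^n}{n!}\int_{D_n}dZ\,\ind(Z\text{ is $t$--connected})\,\varphi(Z)=\mu\int_{\theta\text{ admissible},\ t_{n-1}\le t}d\theta\int d\bar z\;\varphi\big(Z^\e(\theta)+\bar z\big).
\end{equation}
\end{prop}

\begin{proof}
Fix the sequence of pairs. The map $Z\mapsto(\bar z,\eta_1,\dots,\eta_{n-1})$ is linear with unit Jacobian. If $Z$ has this sequence of mergings, the blocks $I_k,J_k$ move independently up to $t_k$, which is the time of their first contact. Their internal motions depend only on $\eta_1,\dots,\eta_{k-1}$. Fix these variables and $V_k$, and apply \eqref{contact} to $X_k$, with the curves $tV_k+\xi_a(t)-\xi_b(t)$, $a\in I_k$, $b\in J_k$. Then replace $V_k$ by $g_k$, which is a translation. This gives $d\eta_k=\e^{d-1}dt_k\,d\sigma(\om_k,g_k)$. We do so for $k=n-1,\dots,1$. Equal merging times correspond to a null set of the new variables.
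\end{proof}

No control of the motion inside a block has been needed. The blocks may recollide, undergo multiple encounters, or form bound states. The next lemma, proved in the Appendix, says that for a fixed typical history none of this happens when $\e$ is small.

\begin{lem}\label{l:gen}
For almost every $\theta$ the following holds.
\begin{enumerate}
\item[(i)] In the motion with $\e=0$, two particles are at the same point during $[0,T]$ only in the $n-1$ prescribed collisions.
\item[(ii)] For small $\e>0$, $\theta$ is admissible and has at most one bond at each time of $[0,T]$. The velocities are bounded uniformly in $\e$, and equal those for $\e=0$ outside intervals $[t_k,t_k+O(\e)]$. The positions converge uniformly.
\end{enumerate}
Moreover, given $s\le T$, $y\in\R^d$ and $a\ne b$, the histories with $t_{n-1}<s$ and $x_a(s)-x_b(s)=y$ at $\e=0$ form a null set.
\end{lem}

\subsection{Marked clusters}

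Fix an integer $m\ge1$, to be chosen in Theorem \ref{t:collapse}. A \emph{marked cluster} $\gamma$ at time $t$ is given by a history $\theta$ with $t_{n-1}\le t$, an index $a\le n$, and the state $z$ of particle $a$ at time $t$. These data determine an initial configuration $Z_\gamma=Z^\e(\theta)+\bar z$. If $\xi_a$ is the path of particle $a$ issued from $Z^\e(\theta)$, then
\begin{equation}\label{centre}
\bar z=\big(x-\xi_a(t)-tV,\ V\big),\qquad V=v-\dot\xi_a(t),
\end{equation}
so that $d\bar z=dz$. We also denote by $\gamma$ the family of the $n$ paths issued from $Z_\gamma$. For fixed $z$, we define a measure on the pairs $(\theta,a)$ by
\begin{equation}
\int M^\e_t(z;d\gamma)\,\varphi(\gamma)=\int_{t_{n-1}\le t}d\theta\sum_{a=1}^nf_0^{\otimes n}(Z_\gamma)\,\varphi(\gamma).
\end{equation}
When $\e>0$, the integral is restricted to the admissible histories with at most $m$ bonds at each time of $[0,t]$.

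\section{The Boltzmann--Grad limit}\label{sec:res}

We now state the convergence (Theorem \ref{t:main}), its two main instances (Corollary \ref{c:cases}), and the estimate that takes the place of stability (Theorem \ref{t:collapse}). By a \emph{solution} of \eqref{boltz} we mean a mild solution in $C([0,T];L^1(\R^{2d}))$ such that $e^{\beta|v|^2}f$ is bounded for some $\beta>0$.

\begin{thm}\label{t:main}
There is $c_d>0$, depending only on $d$, with the following property. Let $\Phi$ satisfy \textup{(H)}, let $f_0$ be continuous and satisfy \eqref{data}, and suppose that $\Lambda\le c_d$. Then \eqref{boltz} has a unique solution $f$ on $[0,T]$, it is non--negative, and for every $j\ge1$
\begin{equation}
\lim_{\e\to0}\ \sup_{0\le t\le T}\big\|F_j^\e(t)-f(t)^{\otimes j}\big\|_{L^1(\R^{2dj})}=0 .
\end{equation}
\end{thm}

The condition $\Lambda\le c_d$ does not involve the depth or the shape of $\Phi$. These affect only the speed of convergence, which we do not estimate. Trapped orbits, singular cross--sections and scattering maps which are not injective in the impact parameter are all allowed.

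\begin{cor}\label{c:cases}
The conclusion of Theorem \ref{t:main} holds
\begin{enumerate}
\item[(a)] for all $A,\alpha$, if $T\le c_d/A$;
\item[(b)] for every $T<\infty$, if $A\le(2/\pi)\,c_d\sqrt\alpha$.
\end{enumerate}
In both cases, for every bounded measurable $\varphi$, the empirical average $\mu^{-1}\sum_a\varphi(z_a(t))$ converges to $\int\varphi f(t)$ in mean square, uniformly in $t\le T$.
\end{cor}

Thus the theorems of Lanford and of Illner and Pulvirenti both extend to all the potentials satisfying (H).

\begin{thm}\label{t:collapse}
Under the hypotheses of Theorem \ref{t:main} there is an integer $m$, depending only on $d,A,T$, such that with probability $1-O(\e)$ every $T$--cluster of the gas has at most $2d\log(1/\e)$ particles, and at most $m$ bonds at each time of $[0,T]$.
\end{thm}

\section{Proofs}\label{sec:proofs}

In Section \ref{s:sum} we bound the sum over the histories with few simultaneous bonds. In Section \ref{s:coll} we show that the other histories do not occur. The solution of the Boltzmann equation is built from the limiting clusters in Section \ref{s:limit}. In Section \ref{s:avoid} we compute the probability that the gas misses a family of paths, and in Section \ref{s:end} we conclude.

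\subsection{The sum over histories}\label{s:sum}

For $\e>0$, let $\Theta_m^\e$ be the set of admissible histories with at most $m$ bonds at each time before $t_{n-1}$, and put $\Gamma=e^{Bm/4}$. For $\e=0$, let $\Theta_m^0$ be the set of all histories, and put $\Gamma=1$.

\begin{prop}\label{p:sum}
If $c_d$ is small enough and $\Lambda\le c_d$, then for all $m\ge1$ and $\e\ge0$
\begin{equation}\label{sum}
\int_{\Theta_m^\e}d\theta\;e^nA^{n-1}e^{-q(Z^\e(\theta))/2}\le C\,\Gamma .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{jacobi},
\[
e^{-q(Z^\e(\theta))/2}\le\prod_ke^{-q(\eta_k)/8}\cdot\frac14\int_0^\infty dR\,e^{-R/4}\,\ind\big(q(Z^\e(\theta))\le R\big).
\]
Fix $n$ and $R$. Put $R'=R+2Bm$ if $\e>0$, and $R'=R$ if $\e=0$. Passing to the frame of a block can only decrease its kinetic energy. So, by \eqref{energy}, at the $k$--th step of the construction we have
\begin{equation}\label{internal}
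\sum_{a=1}^n|\dot\xi_a(t_k)|^2\le R' .
\end{equation}
This condition involves only $t_k$ and the variables of the earlier steps. We keep it and drop all the other constraints, except the ordering of the times.

Given $t_k$ and the earlier variables, we sum over $(a_k,b_k)$ and integrate over $\om_k$ and $g_k$, using $V_k$ in place of $g_k$. By \eqref{eta}, $X_k=c-t_kV_k$ with $c$ independent of $V_k$, and $|g_k|\le|V_k|+|\dot\xi_{a_k}|+|\dot\xi_{b_k}|$. For every $\delta>0$ and $c\in\R^d$,
\begin{equation}\label{gauss}
\int dV\,e^{-\delta(|V|^2+\alpha|c-tV|^2)}\le(\pi/\delta)^{d/2}(1+\alpha t^2)^{-d/2}.
\end{equation}
Hence, by \eqref{internal},
\[
A\sum_{(a_k,b_k)}\int d\sigma\;e^{-q(\eta_k)/8}\le C\lambda(t_k)\sum_{a<b}\big(1+|\dot\xi_a|+|\dot\xi_b|\big)\le C\lambda(t_k)\,n^2\Big(1+\sqrt{R'/n}\Big).
\]
The right side does not depend on the earlier variables. We apply the bound for $k=n-1,\dots,1$ and integrate over the ordered times. Including the factor $1/n!$ in $d\theta$, the result is at most
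\[
\frac{(C\Lambda n^2)^{n-1}}{n!\,(n-1)!}\Big(1+\sqrt{R'/n}\Big)^{n-1}\le(C\Lambda)^{n-1}e^{2n+\sqrt{nR'}}\le(C\Lambda)^{n-1}e^{4n+R'/8}.
\]
The integral over $R$ gives $2\Gamma(C\Lambda)^{n-1}e^{4n}$. After multiplication by $e^n$, this is summable for small $\Lambda$.
\end{proof}

From now on $\Lambda\le c_d$. Define the weight $W(\gamma)=e^{(n+q(Z_\gamma))/2}$. By \eqref{data} and \eqref{jacobi},
\[
n\,W(\gamma)\,f_0^{\otimes n}(Z_\gamma)\le Ae^{-q(\bar z)/2}\cdot e^nA^{n-1}e^{-q(Z^\e(\theta))/2}.
\]
Together with \eqref{centre}, \eqref{sum} and \eqref{gauss}, this gives
\begin{equation}\label{three}
\begin{gathered}
\int M_t^\e(z;d\gamma)\,W\le C\Gamma A,\qquad\int dv\int M_t^\e(x,v;d\gamma)\,W\le C\Gamma\lambda(t),\\
\int dz\int M_t^\e(z;d\gamma)\,W\le C\Gamma A\alpha^{-d/2}.
\end{gathered}
\end{equation}
We record two consequences.

\medskip\noindent
\emph{Large clusters.} Put $L=2d\log(1/\e)$. The same inequality, integrated over $\bar z$ and combined with \eqref{coord}, shows that for each fixed $m$
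\begin{equation}\label{large}
\sum_n\frac{\mu^n}{n!}\int_{D_n}dZ\,f_0^{\otimes n}\,\ind\big(Z\text{ has a history in }\Theta^\e_m,\ n+q(Z)>L\big)\le\mu\,e^{-L/2}\,O(1)=O(\e).
\end{equation}

\noindent
\emph{Uniform integrability.} If $n+q(Z_\gamma)\le R$, then by \eqref{energy} the variables $n,g_k,z$ lie in a bounded set which does not depend on $\e$. By \eqref{three}, the complement of that set gives a contribution to $\int dv\int M_t^\e$ or to $\int dz\int M_t^\e$ which vanishes as $R\to\infty$, uniformly in $\e$. This remains true with an extra factor $1+|v|$. On the bounded set the densities are bounded. We may therefore pass to the limit under these integrals, and apply Fatou's lemma to upper limits, as if the integrands were dominated.

\subsection{Absence of collapse. Proof of Theorem \ref{t:collapse}}\label{s:coll}

We say that the gas is \emph{good up to time $t$} if each of its $t$--clusters has at most $m$ bonds at each time of $[0,t]$. This property becomes stronger as $t$ increases. It suffices to choose $m$ so that the gas is good up to $T$ with probability $1-O(\e)$. The bound on the number of particles then follows from \eqref{insert} and \eqref{large}.

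\medskip\noindent
\emph{Step 1: the first failure.} Suppose that the gas is not good up to $T$. The partition into clusters is right--continuous in time and changes finitely often. For a given set of particles, the times at which it has more than $m$ bonds form a closed set. So there is a first time $t\in(0,T]$ such that the gas is not good up to $t$. Let $Z$ be a $t$--cluster responsible for this. Almost surely its merging times are distinct, and thus just before $t$ it consists of one or two clusters. Consequently $Z$, evolved alone,
\begin{enumerate}
\item[(a)] is $t$--connected;
\item[(b)] has at most $2m$ bonds at each time of $[0,t)$;
\item[(c)] has more than $m$ bonds at some time $u\le t$.
\end{enumerate}
By \eqref{insert}, the probability of failure is at most $\sum_n(\mu^n/n!)\int dZ\,f_0^{\otimes n}$, the integral running over the $Z\in D_n$ that satisfy (a)--(c) for some $t\le T$. By \eqref{large}, with $2m$ in place of $m$, the part with $n+q(Z)>L$ is $O(\e)$.

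\medskip\noindent
\emph{Step 2: change of the reference time.} Suppose now that $n+q(Z)\le L$, and that $\e$ is small, depending on $m$. During $[0,t]$ the centre of mass stays in the ball of radius $L$, and \eqref{energy} gives
\begin{equation}\label{2L}
\sum_a|v_a|^2\le L+4Bm\le2L .
\end{equation}
Let $s$ be the largest multiple of $\e^2$ not exceeding $u$. By (c) and \eqref{2L}, at time $s$ more than $m$ pairs are within distance $2\e$. Let $n-r$ be the number of components of the graph formed by all such pairs. That graph has at most $r(r+1)/2\le r^2$ edges, so $r>\sqrt m$.

Fix $s,n,r$ and bound $f_0^{\otimes n}$ by $A^n$. By Liouville's theorem, it remains to estimate the Lebesgue measure of the possible states at time $s$.

\medskip\noindent
\emph{Step 3: integration from time $s$.} The velocities at time $s$ range over a ball of volume at most $\pi^{dn/2}e^{2L}$, and we keep them fixed. The centre of mass ranges over a volume $CL^d$. Choose a spanning forest of the graph of Step 2, in at most $n^{2r}$ ways. The relative positions along its edges range over a volume $(C\e^d)^r$.

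Take the $n-r$ components as initial blocks. Follow the motion backwards from $s$ to $0$, and then forwards from $s$ to $t$, merging two blocks whenever they come into contact. By (a) there are $n-1-r$ such mergings. They are ordered by the length $\tau\in[0,T]$ of the time interval explored so far. On that interval the current blocks move independently, and their internal motions are determined by the variables already introduced.

Apply \eqref{contact} to the relative position, at time $s$, of the two blocks that merge. Summing over the pair in contact and using \eqref{2L}, each merging contributes at most
\[
\kappa\,\e^{d-1}\sum_{a<b}|v_a-v_b|\,d\tau\le C\e^{d-1}n^{3/2}L^{1/2}\,d\tau .
\]
As in Proposition \ref{p:sum}, we integrate from the last merging to the first. The contribution of $(s,n,r)$ is then at most
\[
\frac{(\mu A)^n}{n!}\cdot\pi^{dn/2}e^{2L}\cdot CL^d\cdot(Cn^2\e^d)^r\cdot\frac{\big(C\e^{d-1}T\,n^{3/2}L^{1/2}\big)^{n-1-r}}{(n-1-r)!}.
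\]
Now use $n\le L$ and
\[
\mu^n\e^{(d-1)(n-1)}=\mu,\qquad\frac1{(n-1-r)!}\le\frac{n^{r+1}}{n!},\qquad\frac{(n^{3/2}L^{1/2})^n}{(n!)^2}\le e^{2n}\Big(\frac Ln\Big)^{n/2}\le e^{2n+L/2}.
\]
The contribution is bounded by $\mu\,e^{C_1L}(\e L^3)^r$, where $C_1$ depends only on $d,A,T$.

There are at most $1+T\e^{-2}$ values of $s$ and $L$ values of $n$, and $r>\sqrt m$. For small $\e$ the total is therefore at most $\e^{\sqrt m/2-C_2}$, where $C_2$ depends only on $d,A,T$. Any $m\ge4(C_2+1)^2$ concludes the proof. \hfill$\Box$

\medskip
We fix this value of $m$ for the rest of the paper.

\subsection{Limiting clusters and the Boltzmann equation}\label{s:limit}

In this subsection $\e=0$, so that $\Gamma=1$ and the kinetic energy is conserved. For a finite family $K$ of piecewise linear paths, set
\[
\psi_t(K)=C_0\sum_{y\in K}\int_0^t\lambda(u)\big(1+|\dot y(u)|\big)\,du .
\]
We claim that $C_0$ and $c_d$ can be chosen, depending only on $d$, so that
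\begin{equation}\label{KP}
\kappa\int dw\,|v-w|\int M_t^0(x,w;d\gamma)\,e^{\psi_t(\gamma)}\le\frac{C_0}2\,\lambda(t)\,(1+|v|).
\end{equation}
Indeed $\sum_a(1+|v_a(u)|)\le2(n+q(Z_\gamma))$. If $C_0\Lambda\le1/8$, it follows that $\psi_t(\gamma)\le(n+q(Z_\gamma))/4$. Also $|v-w|\le(1+|v|)(1+|w|)$ and $1+|w|\le2e^{q(Z_\gamma)/4}$. By \eqref{three}, the left side of \eqref{KP} is at most $2\kappa C\lambda(t)(1+|v|)$. We take $C_0=4\kappa C$ and reduce $c_d$ so that $C_0c_d\le1/8$.

Consider the complete metric space of Borel functions $\nu(t,x,v)\ge0$ with finite norm
\[
\|\nu\|=\sup\frac{|\nu(t,x,v)|}{\lambda(t)(1+|v|)} .
\]
To such a $\nu$ we associate
\begin{equation}\label{pf}
p_t(K)=\exp\Big(-\sum_{y\in K}\int_0^t\nu\big(u,y(u),\dot y(u)\big)\,du\Big),\qquad f(t,z)=\int M_t^0(z;d\gamma)\,p_t(\gamma).
\end{equation}
Replacing $\nu$ by $\tilde\nu$ changes $p_t(\gamma)$ by at most $\|\nu-\tilde\nu\|\,\psi_t(\gamma)/C_0$. By \eqref{KP}, the map $\nu\mapsto\kappa\int|v-w|f(t,x,w)\,dw$ sends the space into itself and is a contraction of ratio $1/2$. From now on $\nu$ is its fixed point:
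\begin{equation}\label{nu}
\nu(t,x,v)=\kappa\int|v-w|\,f(t,x,w)\,dw .
\end{equation}

\begin{prop}\label{p:boltz}
The function $f$ in \eqref{pf} is the unique solution of \eqref{boltz} on $[0,T]$.
\end{prop}

\begin{proof}
By \eqref{three}, $0\le f\le CAe^{-|v|^2/2}$ and $\int(1+|v|)f\,dz$ is bounded. The same estimates make all the integrals below absolutely convergent.

Let $\varphi(t,z)$ be smooth with compact support, and let $\varphi(\gamma)$ denote the sum of $\varphi$ over the states of the particles of $\gamma$ at the current time. Then
\[
\int\varphi f(t)\,dz=\int d\theta\,d\bar z\;f_0^{\otimes n}(Z_\gamma)\,\ind(t_{n-1}\le t)\,p_t(\gamma)\,\varphi(\gamma).
\]
For fixed $(\theta,\bar z)$, the integrand appears at $t=t_{n-1}$ and is absolutely continuous afterwards. Histories with $n=1$ are present from the start and give the initial datum. Thus
\begin{equation}\label{weak}
\begin{split}
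\int\varphi f(t)-\int\varphi(0)f_0={}&\int_0^t\!ds\int dz\;f\,(\partial_s+v\cdot\nabla_x)\varphi\\
&-\int_0^t\!ds\int dz\;\nu(s,z)\int M_s^0(z;d\gamma)\,p_s(\gamma)\,\varphi(\gamma)+\mathcal J,
\end{split}
\end{equation}
where $\mathcal J$ is the sum of the jumps of the histories with $n\ge2$.

To compute $\mathcal J$, remove the last merging, which occurs at a time $s$. The history splits into two histories, on $n_1$ and $n_2$ particles, whose times vary independently in $(0,s)$. The choice of the labels turns $1/n!$ into $1/(2\,n_1!\,n_2!)$. The variables $(\bar z,g_{n-1})$ can be replaced, with unit Jacobian, by the point $x$ of the last collision and its incoming velocities $v,v_*$. We obtain
\[
\mathcal J=\frac12\int_0^t\!ds\int dx\,dv\,dv_*\,d\om\,(g\cdot\om)_-\iint M_s^0(x,v;d\gamma)\,M_s^0(x,v_*;d\gamma_*)\,p_s(\gamma)p_s(\gamma_*)\big[\varphi(\gamma)+\varphi(\gamma_*)+\Delta\varphi\big],
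\]
with $\Delta\varphi=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*)$. By \eqref{nu}, the terms $\varphi(\gamma)+\varphi(\gamma_*)$ cancel the term containing $\nu$ in \eqref{weak}. By Proposition \ref{p:scat} and the symmetry $(v,v_*,\om)\mapsto(v_*,v,-\om)$, the term $\Delta\varphi$ equals $\int_0^t\int\varphi\,Q(f,f)$. Since $Q(f,f)$ is bounded in $L^1$, $f$ is a mild solution in $C([0,T];L^1)$.

For uniqueness we use a Volterra estimate, as in the kinetic bounds of \cite{DHM,OA}. Let $f_1,f_2$ be solutions bounded by a multiple of $e^{-\beta|v|^2}$. Put $\beta(t)=\beta(1-t/2T)$ and $h(t)=\|e^{\beta(t)|v|^2}(f_1-f_2)(t)\|_\infty$. Conservation of energy in a collision gives
\[
|Q(f_1,f_1)-Q(f_2,f_2)|(s)\le\mathrm{const}\cdot h(s)\,(1+|v|)\,e^{-\beta(s)|v|^2}.
\]
Hence $h(t)\le\mathrm{const}\int_0^t(t-s)^{-1/2}h(s)\,ds$. As $h$ is bounded, it vanishes.
\end{proof}

\subsection{The probability of missing a family of paths}\label{s:avoid}

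Let $K$ be a finite family of $C^1$ paths on $[0,t]$, which do not act on the gas. We denote by $p_t^\e(K)$ the probability that the gas is good up to $t$ and that all its particles stay at distance larger than $\e$ from the paths of $K$ during $[0,t]$.

\begin{lem}\label{l:KS}
With an error depending on $K$ only through the number of its paths,
\begin{equation}\label{KS}
p_t^\e(K)=1-\sum_{y\in K}\int_0^t\!ds\int dw\,d\om\,\big((w-\dot y(s))\cdot\om\big)_-\int M_s^\e\big(y(s)+\e\om,w;d\gamma\big)\,\chi^\e\;p_s^\e(K\cup\gamma)+O(\e).
\end{equation}
Here $\chi^\e$ is the indicator that the contact at time $s$ between the marked particle and $y$ is the first contact between $\gamma$ and $K$, ties being resolved lexicographically.
\end{lem}

\begin{proof}
The expected number of particles within distance $\e$ of $K$ at time zero is $O(\mu\e^d)=O(\e)$. By Theorem \ref{t:collapse}, the gas fails to be good with probability $O(\e)$. Up to these errors, $1-p_t^\e(K)$ is the probability that the gas first touches $K$ at a time $s\in(0,t]$ and is good up to $s$.

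Let $Z$ be an $s$--cluster which touches $K$ at that time, and apply \eqref{insert}. The time $s$ is a function of $Z$ evolved alone, and $Z$ is $s$--connected with at most $m$ bonds during $[0,s]$. The rest of the gas must be good up to $s$, miss $Z$ during $[0,s]$, and miss $K$ during $[0,s)$. For fixed $s$, the event that a particle is at distance exactly $\e$ from $K$ at time $s$ is null. Hence the condition on the rest of the gas has probability $p_s^\e(K\cup Z)$, and $Z$ is almost surely unique.

Finally we use the coordinates \eqref{coord}. We apply \eqref{contact} to the position component of $\bar z$, and replace its velocity component by the velocity $w$ of the particle in contact. The factor $\mu\e^{d-1}$ equals one.
\end{proof}

The function $p_t$ of \eqref{pf} satisfies the same equation with $\e=0$ and $\chi^0=1$:
\begin{equation}\label{KS0}
p_t(K)=1-\sum_{y\in K}\int_0^t\!ds\int dw\,d\om\,\big((w-\dot y(s))\cdot\om\big)_-\int M_s^0\big(y(s),w;d\gamma\big)\,p_s(K\cup\gamma).
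\end{equation}
Indeed $p_s(K\cup\gamma)=p_s(K)p_s(\gamma)$, so that by \eqref{nu} the integrand in $s$, summed over $y$, is $-\partial_sp_s(K)$.

We call a family $K$ on $[0,t]$ \emph{regular} if it consists of finitely many continuous, piecewise linear paths, any two of which meet only finitely many times. An \emph{approximation} of $K$, along a sequence $\e\to0$, is a family $K^\e$ of $C^1$ paths $y^\e$, one for each $y\in K$, with these properties: $y^\e\to y$ uniformly, $\dot y^\e$ is uniformly bounded, and $\dot y^\e\to\dot y$ locally uniformly outside a finite set of times.

\begin{prop}\label{p:avoid}
If $K^\e$ approximates a regular family $K$ on $[0,t]$, $t\le T$, then $p_t^\e(K^\e)\to p_t(K)$.
\end{prop}

\begin{proof}
Let $\mathcal D\le1$ be the supremum of
\[
e^{-\psi_t(K)}\limsup_{\e\to0}\big|p_t^\e(K^\e)-p_t(K)\big|
\]
over all $t\le T$, all regular families and all their approximations. Fix $t,K,K^\e$. We compare the integrands of \eqref{KS} and \eqref{KS0} at fixed $(y,s,w,\om,\theta,a)$, with $(w-\dot y(s))\cdot\om<0$.

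We may assume that $s$ is not a corner of $K$, a meeting time of two of its paths, or an exceptional time of the approximation. We may also assume that $t_{n-1}<s$ and that $\theta$ is as in Lemma \ref{l:gen}. By the last statement of that lemma, for almost every $\theta$ the only coincidence between $\gamma$ and $K$ at time $s$ is that of the marked particle with $y$.

The positions of $\gamma$ at a time $u$ depend on $w$ through the term $(u-s)w$. So $\gamma$ meets $K$ before time $s$ only if $w$ lies on one of finitely many locally Lipschitz curves. Since $d\ge2$, this is a null set. Outside it, $K\cup\gamma$ is regular on $[0,s]$. By Lemma \ref{l:gen}(ii), it is approximated by $K^\e\cup\gamma^\e$, where $\gamma^\e$ is the cluster appearing in \eqref{KS}.

We check that $\chi^\e=1$ for small $\e$. There is $\delta>0$ such that, for small $\e$ and $s-\delta\le u<s$, the marked particle has velocity $w$ and
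\[
\big(x_a^\e(u)-y^\e(u)\big)\cdot\om=\e-\int_u^s(w-\dot y^\e)\cdot\om>\e .
\]
For earlier times, and for all the other pairs, the distance between $\gamma^\e$ and $K^\e$ stays bounded away from zero. Hence $\chi^\e=1$. Moreover $f_0^{\otimes n}(Z_{\gamma^\e})\to f_0^{\otimes n}(Z_\gamma)$ by continuity.

By definition, the upper limit of $|p_s^\e(K^\e\cup\gamma^\e)-p_s(K\cup\gamma)|$ is at most $\mathcal D\,e^{\psi_s(K)+\psi_s(\gamma)}$. Uniform integrability and \eqref{KP} now give
\[
\limsup_{\e\to0}\big|p_t^\e(K^\e)-p_t(K)\big|\le\mathcal D\int_0^t\!ds\;e^{\psi_s(K)}\sum_{y\in K}\frac{C_0}2\lambda(s)\big(1+|\dot y(s)|\big)=\frac{\mathcal D}2\big(e^{\psi_t(K)}-1\big).
\]
Therefore $\mathcal D\le\mathcal D/2$, and $\mathcal D=0$.
\end{proof}

\subsection{Convergence. Proof of Theorem \ref{t:main} and Corollary \ref{c:cases}}\label{s:end}

Let $\tilde F_j^\e(t)$ be the part of $F_j^\e(t)$ in which the gas is good up to $t$ and the $j$ particles belong to different $t$--clusters. Let $\mathcal B$ be the exceptional event of Theorem \ref{t:collapse}. Outside $\mathcal B$, at most $j^2LN^{j-1}$ of the $j$--tuples have two members in the same cluster. Thus, uniformly in $t$,
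\[
\big\|F_j^\e(t)-\tilde F_j^\e(t)\big\|_{L^1}\le\mu^{-j}\,\E\big[N^j\ind_{\mathcal B}\big]+j^2L\,\mu^{-j}\,\E N^{j-1}\longrightarrow0,
\]
by the Cauchy--Schwarz inequality and the bounds on the moments of $N/\mu$.

Applying \eqref{insert} and \eqref{coord} to each of the $j$ clusters, we find
\begin{equation}\label{Ftilde}
\tilde F_j^\e(t,z_1,\dots,z_j)=\int\prod_{i=1}^jM_t^\e(z_i;d\gamma_i)\;\ind\big(\text{no bond joins two }\gamma_i\text{ during }[0,t]\big)\;p_t^\e\Big(\bigcup_i\gamma_i\Big).
\end{equation}

Take any sequences $\e\to0$ and $t_\e\to t$ in $[0,T]$. For almost all values of the variables, the histories are as in Lemma \ref{l:gen} and have no merging at time $t$. We may also assume that the limiting clusters $\gamma_i$ do not meet each other during $[0,T]$, since a meeting confines some $x_i-x_{i'}$ to a finite union of Lipschitz curves.

For such values the indicator in \eqref{Ftilde}, taken at time $t_\e$, equals one for small $\e$, and the factors $f_0$ converge. Proposition \ref{p:avoid} applies to $\bigcup_i\gamma_i$ at every fixed time. Since $p_u^\e$ is monotone in $u$ and $p_u$ is continuous, $p_{t_\e}^\e$ converges to $p_t(\bigcup_i\gamma_i)=\prod_ip_t(\gamma_i)$. By uniform integrability and \eqref{pf}, $\tilde F_j^\e(t_\e)\to f(t)^{\otimes j}$ in $L^1$. By Proposition \ref{p:boltz}, $f(t_\e)\to f(t)$ in $L^1$ as well. The sequences being arbitrary, the convergence is uniform in time, and Theorem \ref{t:main} is proved.

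The two cases of Corollary \ref{c:cases} follow from $\Lambda\le AT$ and $\Lambda\le\pi A/(2\sqrt\alpha)$. The empirical average has mean $\int\varphi F_1^\e$ and second moment $\int\varphi^{\otimes2}F_2^\e+\mu^{-1}\int\varphi^2F_1^\e$, which gives the last assertion. \hfill$\Box$

\section{Conclusions}\label{sec:conc}

We have shown that stability of the interaction is not needed for the validity of the Boltzmann equation, for a short time or for a rare cloud in the vacuum. Radial symmetry is not needed either. An unstable gas has configurations of very low energy, but with high probability the dynamics does not reach them on the kinetic time scale. The number of pairs interacting at the same instant inside a cluster stays bounded, and as a result the admissible time depends on the potential only through its range.

Two questions are left open. For large data, our sums converge only while the dynamical clusters are small. To reach the whole lifespan of a regular solution one would have to carry the estimate of Section \ref{s:coll} through the layered expansions of \cite{DHM,OA,DJW}. Also, the lower bound on $\Phi$ is used in \eqref{energy}, so attractive singularities, for which three particles can already release an unbounded energy, are not covered.

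\appendix
\section*{Appendix. On scattering and recollisions}

\noindent\emph{Proof of Proposition \ref{p:scat}.} We follow the flux argument, given in \cite{OA} for radial potentials. The force vanishes for $|y|\ge1$. By uniqueness, an orbit tangent to the unit sphere is a straight line, so every exit from the ball is transversal. Let $\tau(\om,g)\le\infty$ be the exit time.

The map $(\om,g,u)\mapsto(y(u),\dot y(u))$, $0<u<\tau$, is injective, and by Liouville's theorem it carries $d\sigma\,du$ to Lebesgue measure. The energy $|\dot y|^2/4+\Phi(y)$ is conserved. So for $|g|\le R$ the image lies in the bounded set $\{|y|<1,\ |\dot y|^2\le R^2+4B\}$. Hence $\tau$ is integrable on $\{|g|\le R\}$, and finite almost everywhere. Conservation of energy gives $|g'|=|g|$, and Liouville's theorem shows that the passage from entrance to exit preserves the flux. Since $\Phi$ is even, $u\mapsto-y(\tau-u)$ is an orbit. It enters at $(-\om',g')$ and exits at $(-\om,g)$, which proves that the map is an involution. \hfill$\Box$

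\medskip\noindent
\emph{Proof of Lemma \ref{l:gen}.} Fix $n$ and the pairs $(a_k,b_k)$, and let $\e=0$. The segments of free motion are the edges of a tree whose vertices are the collisions. Their velocities depend on the $(\om_k,g_k)$ but not on the times.

Four edges meet at the $k$--th vertex. The difference of the velocities of two of them is $\pm g_k$ if both are incoming, $\pm g_k'$ if both are outgoing, and $\pm\frac12(g_k\pm g_k')$ otherwise. By Proposition \ref{p:scat}, both $g_k$ and $g_k'$ have absolutely continuous distributions. Different vertices have independent parameters, and $d\ge2$. So we may assume that $g_k$ and $g_k'$ are non--zero, and are not parallel to any non--zero velocity difference at another vertex. We fix such parameters and vary the times.

Let $e\ne e'$ be two edges whose closed time intervals contain $u$. Let $k_1,\dots,k_l$ be the vertices on the path of the tree from $e$ to $e'$. Summing the displacements along this path, we see that the two positions at time $u$ differ by
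\[
\sum_{i=1}^lc_i\,(t_{k_i}-u),\tag{A.1}
\]
where $c_i$ is the difference of the velocities of the two edges of the path at $k_i$. We call a vertex \emph{turning} if these edges are both incoming or both outgoing. At a turning vertex, $c_i$ is $\pm g_{k_i}$ or $\pm g_{k_i}'$.

If $l=1$, a coincidence forces $u=t_{k_1}$, which is a prescribed collision. Let $l\ge2$. There is a turning vertex $k_*$, for otherwise time would be strictly monotone along the path, and $e,e'$ would have no time in common. There are two cases.

Suppose that the $c_i$ vanish at all the other vertices. Then none of those is turning, and (A.1) vanishes only for $u=t_{k_*}$. But one of $e,e'$ is separated from $k_*$ by another vertex, along a part of the path on which time is monotone. Its time interval cannot contain $t_{k_*}$, so there is no coincidence.

Otherwise the $c_i$ span at least a plane. If (A.1) vanishes for some $u$, then $\sum_ic_it_{k_i}$ is a multiple of $\sum_ic_i$. This confines the times to a proper linear subspace. Statement (i) follows.

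For $s>t_{n-1}$, the vector $x_a(s)-x_b(s)$ is of the form (A.1) with $u=s$. It is a linear function of the differences $t_k-s$, not identically zero by (i). It therefore takes a given value only on a null set of times. This is the last statement of the lemma.

To prove (ii), let $\tau_k<\infty$ be the exit time of $(\om_k,g_k)$. Repeat the construction \eqref{eta} with a provisional dynamics, in which the pair $a_k,b_k$ follows its two--body orbit during $[t_k,t_k+\e\tau_k]$ and all other motion is free. For small $\e$ these intervals are disjoint. The velocities are bounded, and outside the intervals they equal those for $\e=0$. Hence the positions differ from those for $\e=0$ by $O(\e)$.

In a fixed neighbourhood of $t_k$, the particles $a_k,b_k$ approach linearly before their encounter and separate linearly after it. By (i), all the remaining distances are bounded away from zero. So for small $\e$ the only bonds are the prescribed ones. The provisional motion then solves Newton's equations, and its mergings are those listed in $\theta$. It is therefore the motion issued from $Z^\e(\theta)$. \hfill$\Box$

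\begin{thebibliography}{99}

\bibitem{Al} R.~K.~Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley (1975).

\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella, Cluster expansion for a dilute hard sphere gas dynamics, \emph{J. Math. Phys.} \textbf{63} (2022); arXiv:2205.04110.

\bibitem{DHM} Y.~Deng, Z.~Hani, X.~Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DJW} Y.~Deng, N.~Jiang, Y.~Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{GST} I.~Gallagher, L.~Saint-Raymond, B.~Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, Z\"urich Lectures in Advanced Mathematics, EMS; arXiv:1208.5753.

\bibitem{IP} R.~Illner, M.~Pulvirenti, Global validity of the Boltzmann equation for a two-dimensional rare gas in vacuum, \emph{Comm. Math. Phys.} \textbf{105} (1986), 189--203; erratum and improved result, \textbf{121} (1989), 143--146.

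\bibitem{Ki} F.~King, \emph{BBGKY hierarchy for positive potentials}, Ph.D. thesis, University of California, Berkeley (1975).

\bibitem{KP} R.~Koteck\'y, D.~Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} \textbf{103} (1986), 491--498.

\bibitem{La} O.~E.~Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} \textbf{38}, Springer (1975), 1--111.

\bibitem{OA} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint (September 2026), github.com/openai/math.

\bibitem{PSW} R.~I.~A.~Patterson, S.~Simonella, W.~Wagner, Kinetic theory of cluster dynamics, \emph{Physica D} \textbf{335} (2016); arXiv:1601.05838.

\bibitem{PSS} M.~Pulvirenti, C.~Saffirio, S.~Simonella, On the validity of the Boltzmann equation for short range potentials, \emph{Rev. Math. Phys.} \textbf{26} (2014), 1450001.

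\bibitem{Ru} D.~Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin (1969).

\bibitem{Si} S.~Simonella, Evolution of correlation functions in the hard sphere dynamics, \emph{J. Stat. Phys.} \textbf{155} (2014); arXiv:1205.2789.

\bibitem{Sin} Ya.~G.~Sinai, Construction of a cluster dynamic for the dynamical systems of statistical mechanics, \emph{Vestnik Moskov. Univ. Ser. I Mat. Meh.} \textbf{29} (1974).

\end{thebibliography}

\end{document}
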